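\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\PL}{PL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fk}{\mathbb F_k}
\title{Nielsen classes in Thompson's groups and simple vigorous groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the number of Nielsen classes of generating $k$-tuples in
Thompson's groups $F$, $T$ and $V$, for every $k$. The groups $T$ and $V$
have infinitely many classes for each $k\ge2$, even up to automorphism.
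The group $F$ has infinitely many for $k=2$ and exactly one for each
$k\ge3$. Thus Wiegold's transitivity conjecture does not extend to
finitely presented simple groups, however large $k$ is. More precisely,
if $k\ge3$ and $G$ is $T$ or a finitely generated simple vigorous group,
then the free group of rank $k$ has an epimorphism onto $G$ that is
injective on every proper free factor. All these results rest on a
criterion for absorbing a homeomorphism of small support into a generator.
\end{abstract}

\section{Introduction}\label{sec:intro}
A generating $k$-tuple of a group $G$ defines an epimorphism from the free
group $\Fk$ onto $G$. Two tuples are \emph{Nielsen equivalent} if their
epimorphisms differ by an automorphism of $\Fk$. Allowing automorphisms of
$G$ as well gives coarser classes, called \emph{T-systems}. A tuple is
\emph{redundant} if it is Nielsen equivalent to one with a trivial entry.
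We count these classes in Thompson's groups by studying one operation:
multiplying a generator by a homeomorphism of very small support.

\begin{maintheorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item The groups $T$ and $V$ have infinitely many T-systems of generating
$k$-tuples for every $k\ge2$.
\item The group $F$ has infinitely many T-systems of generating pairs, and
exactly one Nielsen class of generating $k$-tuples for every $k\ge3$.
\end{enumerate}
\end{maintheorem}

For $k\ge3$, part (1) comes from a stronger statement. A group $G$ of
homeomorphisms of the Cantor set is \emph{vigorous} \cite{BEH} if, whenever
$B$ and $C$ are nonempty proper clopen subsets of a clopen set $D$, some
element of $G$ supported in $D$ maps $B$ into $C$. The finitely generated
simple vigorous groups include $V$, the Higman--Thompson groups $V_n'$ and
the Brin--Thompson groups $nV$.

\begin{maintheorem}\label{thm:simple}
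Let $G$ be $T$ or a finitely generated simple vigorous group, and let
$k\ge3$ and $\ell\ge1$. There is a Nielsen class of generating $k$-tuples
of $G$ such that, for every tuple in the class,
\begin{enumerate}
\item any $k-1$ entries freely generate a free group;
\item the entries satisfy no nontrivial relation of length at most $\ell$.
\end{enumerate}
In particular, $G$ has infinitely many T-systems of generating $k$-tuples
that are not redundant.
\end{maintheorem}

Wiegold conjectured that a finite simple group has a single T-system of
generating $k$-tuples for each $k\ge3$; see \cite{Pak}. For infinite
groups, Malyshev and Pak \cite{MP} refer to the conjecture that every
generating $k$-tuple can be connected to a redundant one. By
Theorem~\ref{thm:simple}, both properties fail for all $k\ge3$ in the
finitely presented simple groups $T$ and $V$. By Theorem~\ref{thm:main}(2),
both hold in $F$. Our results leave the conjecture for finite simple
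groups open.

Earlier work on infinite simple groups gives examples of both kinds.
Garion and Glasner proved that a Tarski monster has one Nielsen class for
each $k\ge3$ \cite{GG}. Coulon and Fournier-Facio constructed two-generated
infinite simple characteristic quotients of $\Fk$ \cite{CF}. For $k\ge3$
these have more than one T-system of $k$-tuples, but they depend on $k$ and
are not finitely presented. The hyperbolic groups of Kapovich and Weidmann
\cite{KW}, which have inequivalent tuples of size far above the rank, also
depend on that size.

Bleak, Donoven, Harper and Hyde showed that finitely generated simple
vigorous groups have minimal generating sets of every size $k\ge2$
\cite{BDHH}. Theorem~\ref{thm:simple}(1) gives generating sets that remain
minimal after any sequence of Nielsen moves. For $F$, Golan constructed
common co-generators for finite sets of elements \cite{Golan}. By an
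argument of Evans \cite{Evans}, such co-generators connect redundant tuples
to one another. The main new point for $F$ is that every generating
$k$-tuple with $k\ge3$ is redundant. Our proof also gives a single Nielsen
class for the Higman--Thompson group $F_n$ whenever $k>n$
(Proposition~\ref{prop:PL}).

The tuples in Theorem~\ref{thm:simple} generate because their squares do.
Recovering generation from powers is also the device by which Kapovich
\cite{Kapovich} and Yang \cite{Yang} obtain infinitely many classes of
pairs in other groups. They separate the classes by commutator traces,
which are available only for pairs. We use Whitehead's cut-vertex lemma
instead, as Minsky does in constructing primitive stable representations
\cite{Minsky}.

For a group $A$ of homeomorphisms of a space $X$ and a set $J\subseteq X$,
let $A_J$ be the subgroup of elements supported in $J$. Call a point
\emph{regular} for $A$ if each element of $A$ that fixes it fixes a
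neighbourhood of it pointwise.

\begin{maintheorem}[Absorption criterion]\label{thm:criterion}
Let $A=\langle x,S\rangle$ be a group of homeomorphisms of a Hausdorff
space $X$, where $S$ is finite and $x$ is the identity on an open set $J$.
Let $p\in J$ be a regular point such that
\begin{equation}\label{eq:P}
A=\big\langle\,\Stab_A(p),\ [A_J,A_J]\,\big\rangle .
\end{equation}
Then $p$ has an open neighbourhood $U\subseteq J$ such that, for every
homeomorphism $z$ supported in $U$, the group $\langle xz,S\rangle$ is
normal in $\langle A,z\rangle$ with cyclic quotient. If $z$ lies in the
commutator subgroup of $\langle A,z\rangle$, then
$\langle xz,S\rangle=\langle A,z\rangle$.
\end{maintheorem}

The criterion is proved in Section~\ref{sec:criterion}. We use it to
extract square roots of generators in Section~\ref{sec:simple}, to delete
generators in Section~\ref{sec:F}, and to vary commutators in
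Section~\ref{sec:pairs}.

\medskip
\noindent\textbf{Conventions.}
Maps act on the left, and $[g,h]=ghg^{-1}h^{-1}$. A homeomorphism is
\emph{supported in} $U$ if it fixes every point outside $U$. It has
\emph{small support} if it is the identity on some nonempty open set.
The groups $F$, $T$ and $V$ act on $(0,1)$, on $\R/\Z$ and on the Cantor
set; we take their standard properties from \cite{CFP}. A \emph{syllable}
of a reduced word is a maximal subword that is a power of one generator.
Nielsen equivalence is written $\sim$.

\section{The absorption mechanism}\label{sec:criterion}
We first prove the criterion in a wreath product, and then transfer
finitely many relations to $\Homeo(X)$.

Keep the hypotheses of Theorem~\ref{thm:criterion}. Let $\Omega=Ap$, and
let $\Z[\Omega]$ be the permutation module with basis $e_q$, $q\in\Omega$.
With $\langle\zeta\rangle$ infinite cyclic, put
\[
\Gamma=\Z[\Omega]\rtimes A,\qquad \Lambda=A*\langle\zeta\rangle,\qquad
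\Lambda_0=\langle x\zeta,S\rangle\le\Lambda .
\]
Define $\varphi:\Lambda\to\Gamma$ and $\psi_z:\Lambda\to\Homeo(X)$ to be
the identity on $A$, with $\varphi(\zeta)=e_p$ and $\psi_z(\zeta)=z$.

\begin{lemma}[Normality]\label{lem:normal}
The subgroup $W=\varphi(\Lambda_0)$ is normal in $\Gamma$.
\end{lemma}
\begin{proof}
Since $W$ maps onto $A$, the intersection $M=W\cap\Z[\Omega]$ is an
$A$-submodule. The preimage of $A_J$ in $\Gamma$ is the direct product
\[
\Gamma_J\times\Z[\Omega\setminus J],\qquad
\Gamma_J=\Z[\Omega\cap J]\rtimes A_J .
\]
Let $h\in[A_J,A_J]$. Write $h$ as a product of commutators of elements of
$A_J$ and lift these elements to $W$. The second direct factor is abelian,
so we obtain a lift $\tilde h\in W\cap\Gamma_J$ of $h$. The element $x$
fixes $J$ pointwise and therefore centralizes $\Gamma_J$. Hence
\[
(xe_p)^{-1}\,\tilde h\,(xe_p)\,\tilde h^{-1}=e_{hp}-e_p\in M .
\]
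The class of $e_p$ in $\Z[\Omega]/M$ is thus fixed by $[A_J,A_J]$. It is
also fixed by $\Stab_A(p)$, and so by $A$, in view of \eqref{eq:P}.
Consequently $e_p$ is central in $\Gamma/M$. As $M\le W$ and
$\Gamma=\langle W,e_p\rangle$, the lemma follows.
\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
For each $\lambda\in\ker\varphi$ there is an open neighbourhood $U$ of $p$
such that $\psi_z(\lambda)=1$ for all $z$ supported in $U$.
\end{lemma}
\begin{proof}
We can write $\lambda=\prod_i g_i\zeta^{n_i}g_i^{-1}$ with $g_i\in A$ and
$\sum_i n_ie_{g_ip}=0$. Since $p$ is regular and $X$ is Hausdorff, we can
choose $U$ so that $g_i=g_j$ on $U$ when $g_ip=g_jp$, and
$g_iU\cap g_jU=\emptyset$ otherwise. The conjugates $g_izg_i^{-1}$ and
$g_jzg_j^{-1}$ are equal in the first case and commute in the second.
Collecting equal conjugates gives $\psi_z(\lambda)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
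For each $s\in\{x\zeta\}\cup S$ and $\epsilon=\pm1$,
Lemma~\ref{lem:normal} gives $\lambda_{s,\epsilon}\in\Lambda_0$ with
$\zeta^\epsilon s\zeta^{-\epsilon}\lambda_{s,\epsilon}^{-1}\in\ker\varphi$.
Choose $U\subseteq J$ satisfying Lemma~\ref{lem:transfer} for these
finitely many elements. Then every $z$ supported in $U$ normalizes
$\psi_z(\Lambda_0)=\langle xz,S\rangle$. This group and $z$ generate
$\langle A,z\rangle$, so it is normal and the quotient is generated by the
image of $z$. That image is trivial if $z$ lies in the commutator subgroup.
\end{proof}

\section{The group $T$ and simple vigorous groups}\label{sec:simple}
Fix $k\ge3$. In this section $G$ is either $T$ acting on $X=\R/\Z$, or a
finitely generated simple vigorous group acting on the Cantor set $X$.
A \emph{basic set} is a nonempty open arc with distinct endpoints in the
first case, and a nonempty proper clopen set in the second.

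In the vigorous case we use three results of Bleak, Elliott and Hyde
\cite[Theorems 4.18 and 5.15, Lemmas 5.2 and 5.12, Proposition 5.4]{BEH};
they are also stated in \cite[Section~2]{BDHH}. Here $B$ and $C$ are basic.
\begin{enumerate}
\item[(V1)] The group $G_B$ is nonabelian simple and two-generated.
\item[(V2)] If $B\cup C=X$ and $B\cap C\ne\emptyset$, then
$G=\langle G_B,G_C\rangle$.
\item[(V3)] Let $g_1B,\dots,g_nB$ be pairwise disjoint, with $g_i\in G$.
Every even permutation of these sets, realized by the maps $g_jg_i^{-1}$
and extended by the identity, belongs to $G$.
\end{enumerate}

In both cases $G$ can map any proper closed set into any nonempty open
set. Regular points are dense by Baire's theorem, since the other points
lie in the countably many nowhere dense sets $\partial\Fix(g)$.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item Condition \eqref{eq:P} holds for $A=G$, every basic set $J$ and every
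$p\in J$.
\item For each nonempty open set $U$ there is an involution $\tau\in G$
with $\tau(X\setminus U)\subseteq U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $[G_J,G_J]$-orbit of $p$ is dense in $J$. For vigorous groups this
follows from the definition and (V1). For $T$ it holds because $G_J$
contains a copy of $F$ on each closed dyadic subarc of $J$, and $[F,F]$
has dense orbits in $(0,1)$.

The elements of small support generate a nontrivial normal subgroup, so
finitely many of them, $g_1,\dots,g_n$, generate $G$. Choose an interior
point of each $\Fix(g_i)$. After conjugating by an element that maps these
points into $J$, we may assume that each $g_i$ fixes a nonempty open subset
of $J$ pointwise. Then $g_i$ fixes $h_ip$ for some $h_i\in[G_J,G_J]$, and
so $g_i\in h_i\Stab_G(p)h_i^{-1}$.

(2) There is an element $\tau_0\in G$ of order two: the half-turn, or a
double transposition from (V3). Choose a nonempty open set $O$ disjoint from
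$\tau_0O$, and $g\in G$ with $g(X\setminus U)\subseteq O$. Put
$\tau=g^{-1}\tau_0g$.
\end{proof}

\subsection{Blocked words}
Let $\alpha_1,\dots,\alpha_k$ be a basis of $\Fk$ and put
\[
u=\alpha_1^2\alpha_2^2\cdots\alpha_k^2 .
\]
The second part of the next lemma is a form of the existence of
orbit-blocking words, due to Koch-Hyde, O'Connor, Olive and Shpilrain
\cite{KOOS}. We prove the version that we need.

\begin{lemma}[Separation]\label{lem:separation}
Let $N\ge6\ell$ with $\ell\ge1$, and let $\rho:\Fk\to G$ be a homomorphism.
Suppose that every nontrivial reduced word in $\ker\rho$ has $u^N$ or
$u^{-N}$ as a subword. Then
\begin{enumerate}
\item $\rho$ is injective on every proper free factor of $\Fk$;
\item no nontrivial element of $\ker\rho$ has length at most $\ell$ in any
basis of $\Fk$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a reduced word \emph{unblocked} if it has no subword $u^{\pm2}$.
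The Whitehead graph of a cyclically reduced word has vertices
$\alpha_i^{\pm1}$, and an edge from $b$ to $c^{-1}$ for each pair $bc$ of
cyclically consecutive letters. If the word lies in a proper free factor,
this graph is disconnected or has a cut vertex, by Whitehead's lemma
\cite{Stallings}. A subword $u^{\pm2}$ contributes a cycle passing once
through every vertex. So a cyclically reduced word in a proper free factor
is unblocked, which proves (1).

Let $\beta_1,\dots,\beta_k$ be any basis. As $\ker\rho$ is normal, we may
conjugate this basis so that $\beta_1$ is cyclically reduced in the
$\alpha_i$. Its powers are then unblocked. For $j\ge2$, take $n>|\beta_j|$
and cyclically reduce the primitive element $\beta_1^n\beta_j$. Part of
$\beta_1^n$ survives. Hence the reduced word for $\beta_j$ is a
concatenation $v_1v_2v_3$, where $v_1$ and $v_3$ cancel against
$\beta_1^n$, and $v_2$ survives in the cyclic reduction. These three
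possibly empty words are unblocked.

It follows that an element of length at most $\ell$ in the $\beta_j$ has a
reduced form that is a concatenation of at most $3\ell$ unblocked words.
There are at most $3\ell-1$ junctions, whereas $u^{\pm N}$ contains $3\ell$
nonoverlapping copies of $u^{\pm2}$. So this reduced form has no subword
$u^{\pm N}$, which proves (2).
\end{proof}

\subsection{Configurations and square roots}
A \emph{configuration of depth $N$} consists of elements
$d_0,\dots,d_{k-1}\in G$, pairwise disjoint sets
$E_0,\dots,E_{k-1},P_0,\dots,P_{k-1}\subseteq X$ with union $Y$, and
subsets $K_i\subseteq P_i$. We write $E_{-1}=E_{k-1}$ and require the
following.
\begin{enumerate}
\item[(C1)] The set $K_0$ is empty. For $i\ge1$, the set $K_i$ is basic and
$d_i$ fixes it pointwise.
\item[(C2)] Each $E_i$ is basic, $d_iE_i=E_{i-1}$, and
$d_0d_1\cdots d_{k-1}$ fixes $E_{k-1}$ pointwise.
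\item[(C3)] Let $q\in Y\setminus P_i$ and $n\ne0$, with $|n|\le N$ if
$i=0$. Then $d_i^nq\in P_i\setminus K_i$, except when $n=1$ and $q\in E_i$,
or $n=-1$ and $q\in E_{i-1}$.
\end{enumerate}
Thus the $d_i$ play ping-pong as long as the exponents of $d_0$ stay
bounded. Higher powers of $d_0$ are unconstrained, and they will provide
generation. Put
\[
d_k=(d_0d_1\cdots d_{k-1})^{-1},\qquad K_k=E_{k-1},\qquad
K=K_1\cup\dots\cup K_k .
\]
The sets $K_1,\dots,K_k$ are disjoint, and $d_i$ fixes $K_i$ pointwise for
$1\le i\le k$.

\begin{lemma}\label{lem:pingpong}
Let $v$ be a reduced word in free generators $\delta_1,\dots,\delta_k$ with
no subword $(\delta_1\cdots\delta_k)^{\pm N}$, and let $1\le i\le k$.
If $v\notin\langle\delta_i\rangle$, then $v(d_1,\dots,d_k)K_i$ is disjoint
from $K$.
\end{lemma}
\begin{proof}
Put $\delta_0=(\delta_1\cdots\delta_k)^{-1}$ and write $v$ as a reduced
word $v'$ in the basis $\delta_0,\dots,\delta_{k-1}$. When we substitute
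for $\delta_0$ in $v'$ and reduce, no letter $\delta_k^{\pm1}$ cancels.
Indeed, two successive such letters of opposite sign are separated by a
nontrivial element of $\langle\delta_1,\dots,\delta_{k-1}\rangle$. A
syllable $\delta_0^{\pm n}$ of $v'$ therefore leaves a subword
$(\delta_1\cdots\delta_k)^{\mp(n-1)}$ in $v$. So all exponents of
$\delta_0$ in $v'$ have absolute value at most $N$.

Apply the syllables of $v'$ to a point of $K_i$, from right to left.
Suppose that some $\delta_j$-syllable takes the point into
$P_j\setminus K_j$. By (C3), every later syllable has the same property for
its own index, and the point ends outside $K$.

If $i<k$, discard the rightmost syllable when it is a power of $\delta_i$,
since it fixes the point. The next syllable has an index $j\ne i$, and it
maps $K_i\subseteq P_i$ into $P_j\setminus K_j$.

If $i=k$, the remaining case is that every syllable is one of the
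exceptions in (C3). Then $v'$ traces a path without backtracking in the
cycle $E_{k-1},E_{k-2},\dots,E_0$. This path ends in $K$ only if it returns
to $E_{k-1}$. In that case $v'$ is a power of
$\delta_0\delta_1\cdots\delta_{k-1}=\delta_k^{-1}$, which is excluded.
\end{proof}

\begin{proposition}\label{prop:roots}
Suppose that $G$ is generated by the elements of a configuration of depth
$N$. Then there is an epimorphism $\rho:\Fk\to G$ such that every
nontrivial reduced word in $\ker\rho$ has a subword $u^{\pm N}$.
\end{proposition}
\begin{proof}
The elements $d_1,\dots,d_k$ generate $G$. We choose $a_1,\dots,a_k$ in
turn so that $(a_1^2,\dots,a_i^2,d_{i+1},\dots,d_k)$ generates $G$ for
each $i$.

At step $i$, apply Theorem~\ref{thm:criterion} to the current tuple, with
$x=d_i$, $J=K_i$ and a regular point of $K_i$. This is permitted by
Lemma~\ref{lem:basic}(1). We obtain a nonempty open set $U_i$, which we
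shrink to be a proper subset of $K_i$. Choose an involution $\tau_i\in G$
with $\tau_i(X\setminus U_i)\subseteq U_i$, and put
\[
a_i=\tau_id_i .
\]
The element $z=\tau_id_i\tau_i$ is supported in $U_i$, and
$a_i^2=zd_i=d_iz$. Since $G$ is perfect, the criterion shows that replacing
$d_i$ by $a_i^2$ preserves generation. Hence $\rho(\alpha_i)=a_i$ defines
an epimorphism. The construction also gives
\begin{equation}\label{eq:root}
a_i^{2n}q=d_i^nq,\qquad a_i^{2n+1}q\in U_i
\qquad(q\notin U_i,\ n\in\Z).
\end{equation}

Let $w$ be a nontrivial reduced word with no subword $u^{\pm N}$. Choose
$j$ different from the index of its rightmost syllable, and choose
$q_0\in K_j\setminus U_j$. Apply the syllables of $w$ to $q_0$ from right
to left. We claim that after a syllable $\alpha_i^n$ the point lies in
$U_i$ if $n$ is odd, and outside $K$ if $n$ is even.

By induction, the point lies outside $K_i$ just before this syllable, so
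\eqref{eq:root} applies. This settles the odd case. In the even case,
consider the longest run of consecutive even syllables ending with the
current one. The run started at a point of some $K_l$, where $l$ differs
from the index of its rightmost syllable. By \eqref{eq:root}, it has acted
on that point as $v(d_1,\dots,d_k)$, where $v$ is obtained by halving all
exponents. The word $v$ has no subword $(\delta_1\cdots\delta_k)^{\pm N}$
and is not a power of $\delta_l$. Lemma~\ref{lem:pingpong} proves the claim.

Since $q_0$ lies in $K$ but in no $U_i$, we conclude that
$\rho(w)q_0\ne q_0$.
\end{proof}

\subsection{Configurations in $T$}
Call $d\in T$ a \emph{bump} if its fixed set is an arc $[s,t]$ with dyadic
endpoints and $0<t-s<1/2$, and its slope immediately to the right of $t$
is $2$. A bump moves every point of $(t,s+1)$ towards $s+1$.

\begin{lemma}[Generation]\label{lem:Tgen}
Let $d$ be a bump. For all large $m$, the group $T$ is generated by $d$ and
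the rotation through $2^{-m}$.
\end{lemma}
\begin{proof}
Let $H$ be generated by $d$ and all dyadic rotations. Since $T$ is finitely
generated, it suffices to prove that $H=T$.

First, $H$ can make any proper closed arc arbitrarily short. Rotate the arc
so that it misses $t$. A high power of $d$ maps it into a small
neighbourhood of $[s,t]$, so its length becomes less than $1/2$. Now rotate
it into $(t,s+1)$ and apply a high power of $d$ again. By conjugating $d$,
we see that each point is moved by an element of $H$ supported in an
arbitrarily short arc.

Let $L$ be generated by the elements of $H$ of small support. For
$0<\eta<1$, let $L_\eta\le L$ be generated by those supported in arcs of
length less than $\eta$. We claim that $L_\eta=L$. Let $h\in H$ be
supported in a proper closed arc $[b,c]$. By the previous paragraph, the
stabilizer of $c$ in $L_\eta$ has no other global fixed point. It therefore
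moves $b$ arbitrarily close to $c$ from the left. So an $L_\eta$-conjugate
of $h$ lies in $L_\eta$, and the claim follows.

Next, each $g\in T$ agrees with some element of $H$ near any given point.
Composing $d^{\pm1}$ with rotations gives germs of slope $2^{\pm1}$ at every
point. It also gives germs with left slope $1$ and right slope $2^{\pm1}$
at every dyadic point. So $H$ realizes the one-sided slopes of $g$ at the
given point. Two germs of $T$ at that point with the same one-sided slopes
differ by a dyadic rotation.

By compactness there is $\eta$ such that $g$ agrees with an element of $H$
on each arc of length less than $\eta$. If $h\in H$ is supported in such an
arc and $g=g'\in H$ there, then $ghg^{-1}=g'hg'^{-1}\in L$. Thus
$gLg^{-1}=gL_\eta g^{-1}\le L$. So $L$ is a nontrivial normal subgroup of
the simple group $T$, and $H=T$.
\end{proof}

\begin{proposition}\label{prop:T}
For every $N\ge1$, the group $T$ is generated by the elements of a
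configuration of depth $N$.
\end{proposition}
\begin{proof}
We use dyadic points $0=p_0<p_1<\dots<p_{k-1}=\theta$. For $1\le i<k$,
let $d_i$ be a bump with fixed set $[s_i,t_i]\subset(p_{i-1},p_i)$ which,
near $p_i$, is the translation taking $p_i$ to $p_{i-1}+1$. Such a bump
exists by dyadic piecewise linear interpolation. Let $d_0$ be the rotation
through $\theta$.

The order of the choices matters. First choose $p_1<1/(4N+4)$ and $d_1$.
Then take $m$ large enough for Lemma~\ref{lem:Tgen} to apply to $d_1$ and
for $(p_1,2p_1)$ to contain an odd multiple $\theta$ of $2^{-m}$. Since
$k\ge3$, we may put $p_{k-1}=\theta$ and choose the other points and bumps
afterwards. The rotation through $2^{-m}$ is a power of $d_0$, so
$\langle d_0,d_1\rangle=T$.

Put $E_i=(p_i-\varepsilon,p_i+\varepsilon)$. Take $\varepsilon>0$ so small
that these arcs miss all the $[s_j,t_j]$ and that $d_i$ is a translation on
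$E_i$. Put
\[
P_0=[\theta+\varepsilon,1-\varepsilon],\qquad
P_i=[p_{i-1}+\varepsilon,p_i-\varepsilon],\quad K_i=(s_i,t_i)
\quad(1\le i<k).
\]
Conditions (C1) and (C2) are immediate. For $i=0$, condition (C3) follows
from $2\varepsilon<\theta$ and $(N+1)\theta<1/2$.

For $i\ge1$, the complement of $P_i$ is the arc
$(p_i-\varepsilon,p_{i-1}+1+\varepsilon)$, which begins with $E_i$ and ends
with $E_{i-1}$. We have
\[
\begin{aligned}
d_i\,[p_i+\varepsilon,\,s_i+1)&=[p_{i-1}+1+\varepsilon,\,s_i+1),\\
d_i^{-1}\,(t_i,\,p_{i-1}+1-\varepsilon]&=(t_i,\,p_i-\varepsilon].
\end{aligned}
\]
Each arc on the right lies in $P_i\setminus K_i$ and in the corresponding
arc on the left. This gives (C3).
\end{proof}

\subsection{Configurations in vigorous groups}
\begin{proposition}\label{prop:vigorous}
For every $N\ge1$, a finitely generated simple vigorous group $G$ is
generated by the elements of a configuration of depth $N$.
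\end{proposition}
\begin{proof}
Say that $B$ is \emph{wandering} for $g$ if the sets $g^nB$, $n\in\Z$, are
pairwise disjoint. Any nonempty proper clopen subset $B$ of a clopen set
$D$ is wandering for some element of $G_D$. Indeed, choose $g\in G_D$ with
$gB\subsetneq B$ and $f\in G_D$ with $fB\subseteq B\setminus gB$, and take
$f^{-1}gf$.

Choose a basic set $I$ that is wandering for an element $d_0$. Inside $I$
choose disjoint basic sets $E_0,\dots,E_{k-2},P_1,\dots,P_{k-1}$ such that
$E_i=g_iE_0$, with $g_i\in G$ and $g_0=1$. Put $g_{k-1}=d_0$ and
$E_{k-1}=d_0E_0$. Let $Z$ be the union of these $2k-1$ sets, and put
\[
Y=\bigcup_{|n|\le N}d_0^nZ,\qquad P_0=Y\setminus Z .
\]
Since $Z\subseteq I\cup d_0E_0$, condition (C3) holds for $i=0$.

Fix $1\le i<k$ and partition $P_i$ into basic sets $K_i,Q,R$. Choose
$t\in G$ supported in $(Y\setminus P_i)\cup Q$ for which $Y\setminus P_i$
is wandering, and choose $h\in G$ with $hE_0\subseteq R$. Let $\pi\in G$ be
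the three-cycle
\[
tg_iE_0\longrightarrow g_{i-1}E_0\longrightarrow hE_0\longrightarrow tg_iE_0
\]
given by (V3), and put $d_i=\pi t$. This element is supported in
$Y\setminus K_i$ and agrees with $g_{i-1}g_i^{-1}$ on $E_i$. Conditions
(C1) and (C2) follow.

Let $q\in Y\setminus P_i$ and $n\ge1$. If $q\notin E_i$, the points
$tq,t^2q,\dots$ are fixed by $\pi$, so $d_i^nq=t^nq\in Q$. If
$q\notin E_{i-1}$, the points $q,t^{-1}q,\dots$ are fixed by $\pi$, so
$d_i^{-n}q=t^{-n}q\in Q$. Together with $d_iE_i=E_{i-1}$, this gives (C3).

Finally, by (V1), we can multiply $d_1$ and $d_2$ by two generators of
$G_{X\setminus Y}$. This does not affect (C1)--(C3). Let $H$ be the group
generated by the resulting elements $d_0,\dots,d_{k-1}$. The set $Y$ is
wandering for $b=d_0^{2N+2}$. Put $B=X\setminus(Y\cup bY)$ and let
$g,g'\in G_B$. The group $\langle d_1,d_2\rangle$ contains an element $gy$
with $y\in G_Y$, and its conjugate by $b$ contains an element $g'y'$ with
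$y'\in G_{bY}$. Their commutator is $[g,g']$. Since $G_B$ is perfect, $H$
contains $G_B$, and hence also $G_{b^2B}$. The sets $B$ and $b^2B$ cover
$X$ and both contain $b^4Y$. So $H=G$ by (V2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take $N=6\ell$. Proposition~\ref{prop:T} or~\ref{prop:vigorous}, followed
by Proposition~\ref{prop:roots}, gives an epimorphism to which
Lemma~\ref{lem:separation} applies. Its Nielsen class satisfies (1) and
(2), and so does its T-system. By (1), its tuples are not redundant. Since
$G$ is not free, any one T-system satisfies (2) for only finitely many
$\ell$. Hence infinitely many T-systems arise.
\end{proof}

\section{The group $F$ and its relatives}\label{sec:F}
Let $\PL_+[0,1]$ be the group of increasing piecewise linear homeomorphisms
with finitely many breakpoints. An \emph{orbital} of $g$ is a component of
$[0,1]\setminus\Fix(g)$. Call a subgroup \emph{irreducible} if it has no
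global fixed point in $(0,1)$. Each of its orbits in $(0,1)$ then
accumulates at both $0$ and $1$. Put $\sigma(g)=(g'(0),g'(1))$.

\begin{proposition}\label{prop:PL}
Let $G\le\PL_+[0,1]$ be finitely generated and irreducible. Suppose that
$G/[G,G]\cong\Z^d$ and $\sigma(G)=\lambda^\Z\times\mu^\Z$ with
$\lambda,\mu\ne1$. Then, for each $k>d$, all generating $k$-tuples of $G$
are Nielsen equivalent.
\end{proposition}

The hypotheses hold for $F$ with $d=2$, and for $F_n$ with $d=n$
\cite{Brown}. Fix such a group $G$. A tuple $(x,y,S)$ in $G$ is
\emph{adapted} if $\sigma(x)=(\lambda,1)$, $\sigma(y)=(1,\mu)$, and
$\sigma$ is trivial on the entries of the possibly empty tuple $S$.

To delete a generator $z$, we first make the group generated by the other
entries irreducible. We then use that group to shrink the support of $z$
until $z$ can be absorbed.

\begin{lemma}[General position]\label{lem:general}
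If $\langle x,y,S,z\rangle\le\PL_+[0,1]$ is irreducible, then so is
$\langle xz^n,yz^m,S\rangle$ for some integers $n$ and $m$.
\end{lemma}
\begin{proof}
We claim that $P=\Fix(xz^n)\setminus\Fix(z)$ is finite for all large $n$.
Otherwise there is an orbital $(a,b)$ of $z$ such that, for infinitely many
$n\ge1$, we have $z^n=x^{-1}$ near some point $t_n\in(a,b)$. By symmetry,
assume that $z$ moves the points of $(a,b)$ to the right. Pass to a
subsequence with $t_n\to t$. Then $z^nt_n\to x^{-1}t$, and both limits lie
in $[a,b]$.

If $t>a$, all but boundedly many of $t_n,zt_n,\dots,z^{n-1}t_n$ lie in the
last linear piece of $z$ in $(a,b)$. So the right slope of $z^n$ at $t_n$
tends to $0$. If $x^{-1}t<b$, all but boundedly many lie in the first
linear piece, and this slope tends to infinity. Both cases are impossible,
because $x^{-1}$ has finitely many slopes. Hence $t=a$ and $x^{-1}a=b$.
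But then $z^nt_n=x^{-1}t_n>b$, a contradiction. This proves the claim.

Fix $n$ with $P$ finite. Each $p\in P$ has infinite $z$-orbit, so
$yz^mp=p$ for at most one $m$. Choose $m$ so that $yz^m$ moves every point
of $P$. A global fixed point of $\langle xz^n,yz^m,S\rangle$ then lies
outside $P$. It is therefore fixed by $z$, and so also by $x$, $y$ and $S$.
Thus it is $0$ or $1$.
\end{proof}

\begin{lemma}[Compression]\label{lem:compression}
Let $(x,y,S)$ be adapted, and suppose that $A=\langle x,y,S\rangle$ is
irreducible. Let $J=(j,1)$ be an interval on which $x$ and $S$ act
trivially.
\begin{enumerate}
\item Condition \eqref{eq:P} holds for all $p\in J$ sufficiently close
to $1$.
\item Arbitrarily close to $1$ there are points $p$, regular for $G$, such
that $A$ can map any compact subinterval of $(0,1)$ into any neighbourhood
of $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $y$ is trivial near $0$, some $A$-conjugate $y_0$ of $y$ is
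supported in $J$. Let $(s,1)$ be the last orbital of $y_0$. Choose an
$A$-conjugate $y_1$ of $y$ supported in $(s',1)$, where $s<s'<1$. The maps
$y_1$ and $y$ have the same slope at $1$, so they agree on an interval
$(r,1)\subseteq J$.

Given $p\in(r,1)$, choose a power $b$ of $y_0$ with $bs'>p$. Then
$by_1^{-1}b^{-1}$ fixes $p$, so $h=[y_1,b]\in[A_J,A_J]$ satisfies $hp=yp$.
Thus $h^{-1}y$, $x$ and the entries of $S$ all fix $p$, and \eqref{eq:P}
follows.

(2) Let $M$ be the set of points of $(0,1)$ with the stated compression
property. It is $A$-invariant and closed in $(0,1)$. The first orbital of
$x$ is an interval $(0,q)$ with $q<1$. The group $A$ can move any compact
interval into $(0,q)$, and powers of $x$ then push it towards $q$. Hence
$q\in M$, and $M$ accumulates at $1$.

Compressing an interval that contains two points of $M$ shows that $M$ has
no isolated points. So $M\cap(r,1)$ is uncountable for every $r<1$. Only
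countably many points fail to be regular for $G$, since each
$\partial\Fix(g)$ is finite.
\end{proof}

\begin{lemma}[Deletion]\label{lem:deletion}
Let $(x,Y),(x,Y_1),\dots,(x,Y_r)$, $r\ge0$, be adapted tuples with the same
first entry, and let $z\in[G,G]$. Suppose that $A=\langle x,Y\rangle$ is
irreducible and that
\[
\langle A,z\rangle=\langle x,Y_1\rangle=\dots=\langle x,Y_r\rangle=G .
\]
Then $z$ has an $A$-conjugate $z'$, supported in $\Fix(x)$, such that
\[
\langle xz',Y\rangle=\langle xz',Y_1\rangle=\dots=\langle xz',Y_r\rangle=G .
\]
\end{lemma}
\begin{proof}
Choose $p$ as in Lemma~\ref{lem:compression}(2) for $A$, so close to $1$
that Lemma~\ref{lem:compression}(1) applies to all $r+1$ tuples. Let $U$ be
the intersection of the neighbourhoods supplied for them by
Theorem~\ref{thm:criterion}. Since $\sigma(z)=(1,1)$, the element $z$ is
supported in a compact subinterval of $(0,1)$. So it has an $A$-conjugate
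$z'$ supported in $U$. Each of the tuples generates $G$ together with $z'$,
and $z'\in[G,G]$. The last assertion of Theorem~\ref{thm:criterion}
completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:PL}]
The map $\sigma$ factors through $G/[G,G]$. Choose a basis $b_1,\dots,b_d$
of this quotient with $\sigma(b_1)=(\lambda,1)$, $\sigma(b_2)=(1,\mu)$, and
$\sigma(b_i)=(1,1)$ for $i\ge3$. By the Euclidean algorithm, any generating
$k$-tuple is Nielsen equivalent to one with image
$(b_1,\dots,b_d,0,\dots,0)$. Such a tuple is adapted.

Since $k>d$, we can write it as $(x,y,S,z)$ with $z\in[G,G]$. By
Lemma~\ref{lem:general} we may assume that $\langle x,y,S\rangle$ is
irreducible. Lemma~\ref{lem:deletion} with $r=0$ then gives
\[
(x,y,S,z)\sim(x,y,S,z')\sim(xz',y,S,z')\sim(xz',y,S,1).
\]
The image in the abelianization is unchanged. Repeating this step, we reach
a generating $d$-tuple with image $(b_1,\dots,b_d)$, followed by $k-d$
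trivial entries.

It remains to compare two such $d$-tuples $(x,Y)$ and $(x',Y')$. Changing
one entry at a time gives a sequence $Y=Y_1,Y_2,\dots,Y_d=Y'$. We construct
an element $c$ with $\langle c,Y_j\rangle=G$ for all $j$.

Start with a conjugate $c$ of $x$ whose first orbital meets the last
orbital of the first entry of $Y$ and that of $Y'$. Then each $(c,Y_j)$ is
adapted and generates an irreducible group that maps onto $G/[G,G]$.
These properties persist when $c$ is multiplied by an element of $[G,G]$
supported in $\Fix(c)$.

Suppose that $\langle c,Y_i\rangle=G$ for all $i<j$. As $G$ is finitely
generated, there are $z_1,\dots,z_m\in[G,G]$ with
$\langle c,Y_j,z_1,\dots,z_m\rangle=G$. Lemma~\ref{lem:deletion} absorbs
$z_m,\dots,z_1$ into $c$ one after another, while keeping
$\langle c,Y_i\rangle=G$ for $i<j$. Induction on $j$ gives the required $c$.

We finish with the exchange argument of \cite{Evans}. Consecutive terms of
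\[
(x,Y_1),\ (c,Y_1),\ (c,Y_2),\ \dots,\ (c,Y_d),\ (x',Y_d)
\]
are generating tuples that differ in at most one entry. If $(g,R)$ and
$(g',R)$ both generate $G$, then
\[
(g,R,1)\sim(g,R,g')\sim(1,R,g')\sim(g',R,1).
\]
Hence $(x,Y,1)\sim(x',Y',1)$.
\end{proof}

\section{Generating pairs}\label{sec:pairs}
Let $G$ be $F$, $T$ or $V$. For $g\in G$, let $\nu(g)$ be the number of
boundary points of $\Fix(g)$, which is finite. By Rubin's theorem
\cite{Rubin}, every automorphism of $G$ is conjugation by a homeomorphism
of the space on which $G$ acts. Nielsen moves preserve the commutator of a
pair up to conjugation and inversion. Therefore $\nu([x,y])$ depends only
on the T-system of $(x,y)$.

\begin{proposition}\label{prop:pairs}
In each of $F$, $T$ and $V$, the function $\nu([x,y])$ is unbounded on
generating pairs.
\end{proposition}
\begin{proof}
Irrational points are regular for all three groups. We first find a
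generating pair $(x,y)$ and an irrational point $p\ne y^{-1}p$ such that
$x$ is trivial near $p$ and near $y^{-1}p$, and
Theorem~\ref{thm:criterion} applies at $p$.

For $F$, take an adapted generating pair and $p$ close to $1$, and use
Lemma~\ref{lem:compression}(1). For $T$, take a bump $x$ and a rotation $y$
as in Lemma~\ref{lem:Tgen}, with the angle of $y$ less than half the length
of $\Fix(x)$, and use Lemma~\ref{lem:basic}(1).

For $V$, let this pair from $T$ act on the Cantor set. The natural map to
the circle is $T$-equivariant and injective over irrational points. So
\eqref{eq:P} holds for $T$ at every irrational point of the preimage of a
basic arc. The group $V$ is generated by $T$ and one element $z_0$ of small
support, namely the generator $\pi_0$ of \cite[Section~6]{CFP}. After
conjugating by an element of $T$, we may assume that $z_0$ is supported in
a neighbourhood given by Theorem~\ref{thm:criterion} and lying over the
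left half of the fixed arc of $x$. Since $V$ is perfect, $(xz_0,y)$
generates $V$. Replace $x$ by $xz_0$, choose $p$ and $y^{-1}p$ over the
right half of that arc, and use Lemma~\ref{lem:basic}(1) for $V$.

In each case, shrink the neighbourhood $U$ of $p$ given by
Theorem~\ref{thm:criterion} so that $y^{-1}U$ is disjoint from $U$ and
fixed pointwise by $x$. For every $z\in[G,G]$ supported in a compact subset
of $U$, the pair $(xz,y)$ generates $G$. Since $xz$ fixes $y^{-1}U$
pointwise, $[xz,y]$ agrees with $z$ on $U$. Hence
$\nu([xz,y])\ge\nu(z)$. The right side is arbitrarily large when $z$ is a
product of many nontrivial elements of $[F,F]$ supported in disjoint closed
intervals inside $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=2$ of both parts is Proposition~\ref{prop:pairs}. For $k\ge3$,
part (1) follows from Theorem~\ref{thm:simple}, and part (2) is
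Proposition~\ref{prop:PL} with $G=F$ and $d=2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDHH} C.~Bleak, C.~Donoven, S.~Harper and J.~Hyde,
\emph{Generating simple vigorous groups}, arXiv:2607.21754.
\bibitem{BEH} C.~Bleak, L.~Elliott and J.~Hyde,
\emph{Sufficient conditions for a group of homeomorphisms of the Cantor set
to be 2-generated}, J.~Inst. Math. Jussieu (2024).
\bibitem{Brown} K.~S.~Brown, \emph{Finiteness properties of groups},
J.~Pure Appl. Algebra \textbf{44} (1987), 45--75.
\bibitem{CFP} J.~W.~Cannon, W.~J.~Floyd and W.~R.~Parry,
\emph{Introductory notes on Richard Thompson's groups},
Enseign. Math. \textbf{42} (1996), 215--256.
\bibitem{CF} R.~Coulon and F.~Fournier-Facio,
\emph{Infinite simple characteristic quotients}, arXiv:2312.11684.
\bibitem{Evans} M.~J.~Evans, \emph{T-systems of certain finite simple
groups}, Math. Proc. Cambridge Philos. Soc. \textbf{113} (1993), 9--22.
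\bibitem{GG} S.~Garion and Y.~Glasner,
\emph{Highly transitive actions of $\mathrm{Out}(F_n)$}, arXiv:1008.0563.
\bibitem{Golan} G.~Golan, \emph{The ``spread'' of Thompson's group $F$},
arXiv:2402.19444.
\bibitem{Kapovich} I.~Kapovich, \emph{Nielsen classes in outer automorphism
groups of free groups}, arXiv:2608.12201.
\bibitem{KW} I.~Kapovich and R.~Weidmann,
\emph{Nielsen equivalence in a class of random groups}, arXiv:1309.7458.
\bibitem{KOOS} L.~Koch-Hyde, S.~O'Connor, E.~Olive and V.~Shpilrain,
\emph{Orbit-blocking words in free groups}, arXiv:2505.00477.
\bibitem{MP} A.~Malyshev and I.~Pak,
\emph{Growth in product replacement graphs}, arXiv:1304.5320.
\bibitem{Minsky} Y.~Minsky, \emph{On dynamics of $\mathrm{Out}(F_n)$ on
$\mathrm{PSL}_2(\mathbb C)$ characters},
Israel J.~Math. \textbf{193} (2013), 47--70.
\bibitem{Pak} I.~Pak, \emph{What do we know about the product replacement
algorithm?}, in: Groups and Computation III, de Gruyter, 2001, 301--347.
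\bibitem{Rubin} M.~Rubin, \emph{On the reconstruction of topological spaces
from their groups of homeomorphisms},
Trans. Amer. Math. Soc. \textbf{312} (1989), 487--538.
\bibitem{Stallings} J.~R.~Stallings, \emph{Whitehead graphs on
handlebodies}, in: Geometric Group Theory Down Under, de Gruyter, 1999,
317--330.
\bibitem{Yang} W.~Yang, \emph{Infinitely many Nielsen classes in mapping
class groups and free-group automorphism groups}, arXiv:2610.08857.
\end{thebibliography}
\end{document}
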